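\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\bu}{{\mathbf u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Unique ergodicity of the Toda hierarchy]{Jacobi matrices and unique ergodicity of the Toda hierarchy}
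\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Toda hierarchy is uniquely ergodic on the set of bounded Jacobi matrices with a given Lyapunov exponent $\gamma$, for every $\gamma$ that can occur, and that every orbit in this set equidistributes. The invariant measure $\mu_\gamma$ depends continuously on $\gamma$. In particular, it is the limit of the Haar measures of any finite gap tori whose Lyapunov exponents converge to $\gamma$. Apart from point masses at diagonal matrices, the hierarchy has no other ergodic invariant measures. No regularity of the spectrum, the density of states, or the measures is assumed.
\end{abstract}
\maketitle

\section{Introduction and basic setup}
\subsection{Introduction}
In this paper, we find all invariant probability measures of the Toda hierarchy on uniformly bounded Jacobi matrices. We also show that these measures govern the long time behavior of every bounded Jacobi matrix that has a Lyapunov exponent. The model for such results is the finite gap case. There the spectrum determines a torus, the Toda flows act on it by translations, and Haar measure is the only measure that is invariant under all of them. In general there is no torus, but we will see that there is still exactly one measure.

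Our point of departure is the work of Hur and Remling \cite{HR}. They parametrize the set $\cL$ of all Lyapunov exponents by slit domains and, building on Kotani and Carmona-Kotani \cite{Kot85,CarKot}, they represent each $\gamma\in\cL$ by a shift invariant measure. That measure is assembled from subsequential limits of finite gap measures, and it is not canonical. They also prove, extending a result of Knill \cite{Knill}, that Toda flows conserve $\gamma$. Our main theorem is a converse: nothing else is conserved that an invariant measure could detect.

A canonical measure was previously available for special $\gamma$. For the Green function of a homogeneous set, there is an infinite-dimensional torus, by work of Sodin-Yuditskii and Vinnikov-Yuditskii \cite{SodYud,VinYud}, and Volberg-Yuditskii \cite{VolYud} treat certain more general Widom sets. For positive Lyapunov exponents, there are the generalized Gibbs measures of the Toda lattice \cite{Spo,KXZ}. A general construction has been proposed in the physics literature, originally for the KdV equation: one lets the genus of a finite gap torus tend to infinity and calls the limit of the Haar measures a \textit{soliton gas} \cite{EKMV,El03}. The existence of this limit is taken as an assumption there; see, for example, \cite{El16}. We will prove it for Jacobi matrices, with no conditions on the sizes of the individual bands and gaps.

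\subsection{Basic setup}
We follow the notation of \cite{HR} where possible. Let $\cJ_2$ be the set of Jacobi matrices
\[
(Ju)_n=a_nu_{n+1}+a_{n-1}u_{n-1}+b_nu_n ,\qquad a_n\ge 0,\ b_n\in\R,
\]
on $\ell^2(\Z)$ with $\|J\|\le 2$; any other bound can be reduced to this one by scaling. With the product topology, $\cJ_2$ is a compact metric space on which the shift $S$ acts. The subset $\cJ_+$ of those $J$ with $a_n>0$ for all $n$ is dense. We write $f(J)_{mn}$ for matrix elements and $\rho_n$ for the spectral measure of $\delta_n$. Convergence of measures is always weak-$*$ convergence, and invariant measures are probability measures.

Put $\Phi_\nu(z)=\int\ln|s-z|\,d\nu(s)$. The set $\cL$ of \textit{Lyapunov exponents} consists of the functions
\[
\gamma(z)=-\ln A+\Phi_{dk}(z)
\]
for which $A>0$, $dk$ is a probability measure on $[-2,2]$, and $\gamma\ge 0$ on $\C$. The pair $(A,dk)$ is determined by $\gamma$, and $A\le 1$. The \textit{density of states} $dk$ has a locally bounded potential, so it has finite energy and no atoms. Convergence in $\cL$ means convergence of $A$ and $dk$, and the sets $\{A\ge c\}$, $c>0$, are compact \cite[Section 4]{HR}.

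Let $\cJ(\gamma)$ be the set of $J\in\cJ_+$ that \textit{have Lyapunov exponent} $\gamma$, in the sense that
\[
\lim_{L\to\infty}\frac1L\sum_{n=1}^L\ln a_{\pm n}=\ln A,\qquad
\lim_{L\to\infty}\frac1L\sum_{n=1}^L d\rho_{\pm n}=dk
\]
for both signs. If $\mu$ is shift invariant and $\int\ln a_0\,d\mu>-\infty$, then the ergodic theorem shows that $\mu$-almost every $J$ lies in $\cJ(\gamma_J)$ for some $\gamma_J\in\cL$, the Lyapunov exponent of its ergodic component.

A \textit{finite gap set} $E\subset[-2,2]$ is a finite union of compact intervals of positive length. Its capacity $A=\capa E$ and equilibrium measure $dk=d\omega_E$ define an element $\gamma_E\in\cL$ that vanishes on $E$. These $\gamma_E$ are dense in $\cL$ \cite[Section 3]{HR}. The reflectionless Jacobi matrices with spectrum $E$ form a torus contained in $\cJ(\gamma_E)$, on which the shift and the Toda flows act by translations \cite[Chapters 9, 13]{Teschl}. We denote its Haar measure by $\mu_E$.

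The Toda flow of a real polynomial $p$ is defined by
\[
\dot J=[B_p,J],\qquad B_p=\tfrac12\bigl(p(J)_+-p(J)_-\bigr),
\]
where $\pm$ refers to the strictly upper and lower triangular parts. We denote the time one map by $\varphi_p$ and the derivative along the flow by $\partial_p$. The $\varphi_p$ are homeomorphisms of $\cJ_2$ that commute with $S$, and $\varphi_{p+q}=\varphi_p\varphi_q$; see \cite[Chapter 12]{Teschl}, \cite[Section 10]{HR}, \cite{Rem}. A measure is \textit{Toda invariant} if it is invariant under all $\varphi_p$. Shift invariance is not part of this definition.

Let $\cB$ be the space of real power series $f=\sum c_jx^j$ for which the seminorm $\|f\|_{\cB}=\sum j2^j|c_j|$ is finite. Since $\|B_p\|\le\|p\|_{\cB}$, the group law gives $\|\varphi_pJ-\varphi_qJ\|\le4\|p-q\|_{\cB}$. The hierarchy thus extends to a continuous action of $\cB$ (compare \cite{OngRem}), with the same invariant measures. To speak of a typical flow, we put the product of Lebesgue measures $d\xi$ on $\Xi=[0,1]^{\N}$ and let
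\[
f_\xi(x)=\sum_{j\ge1}\xi_j\frac{x^j}{j!}.
\]

\subsection{Overview of main results}
The main results are in Section 6. Theorem \ref{TUE} says that for every $\gamma\in\cL$, there is exactly one Toda invariant measure $\mu_\gamma$ on $\cJ(\gamma)$, and that $\mu_\gamma$ depends continuously on $\gamma$. So $\mu_{E_n}\to\mu_\gamma$ whenever $\gamma_{E_n}\to\gamma$. Theorem \ref{TEQ} says that for \textit{every} $J\in\cJ(\gamma)$ and $F\in C(\cJ_2)$,
\[
\frac1T\int_0^TF(\varphi_{tf_\xi}J)\,dt\to\int F\,d\mu_\gamma\qquad\textrm{in }L^1(\Xi).
\]
This applies, for instance, to every almost Mathieu or Fibonacci operator and to almost every sample of a bounded Anderson model, after scaling. Theorem \ref{TCL} says that the $\mu_\gamma$ and the point masses at diagonal matrices are all the ergodic Toda invariant measures on $\cJ_2$. In Section 7, we add that $\mu_\gamma$-almost every $J$ has pure point spectrum on $\{\gamma>0\}$.

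The proofs revolve around the currents of the conservation laws, which are introduced in Section 2. In Section 3, we compute their time averages for an arbitrary $J\in\cJ(\gamma)$. The answer is the equation of state of soliton gas theory and generalized hydrodynamics \cite{El03,Doy,SpoCR}. It was established by Aggarwal \cite{Agg} in thermal equilibrium and by Aggarwal-Nicoletti \cite{AggNic} for independent initial data of low density. Those proofs rest on localization, which is not available here, and we work at complex energies instead. As in the method of compensated compactness \cite{Tar}, the time averages then determine the averages of all determinants of currents.

In Section 4, we show that the averages of these determinants identify a Toda invariant measure. That they should do so is suggested by the work of Babelon-Bernard-Smirnov and Nakayashiki-Smirnov \cite{BBS,NakSmi} on observables modulo total derivatives, and by the determinant formulae of Jimbo-Miwa-Smirnov \cite{JMS} for spin chains; our argument does not use their results. In Section 5, we prove that a limit of Haar measures cannot split into a mixture of different Lyapunov exponents.

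\section{Currents and energies}
Let $P$ be the projection onto the sites $n\le0$. The commutator $K=[P,J]$ acts only on the sites $0,1$, and we identify it with a $2\times2$ matrix:
\[
K=\begin{pmatrix}0&a_0\\-a_0&0\end{pmatrix}.
\]
Write $r_z(s)=1/(s-z)$. The \textit{currents} are the functions
\[
Q_n(f,g)=Q_n(f,g;J)=\sum_{j\le n<m}f(J)_{jm}\,g(J)_{jm},
\]
and we abbreviate $Q=Q_0$. Since $Q(f,g)=-\frac12\tr\bigl([P,f(J)][P,g(J)]\bigr)$, we have $|Q(f,g)|\le\|f\|_{\cB}\|g\|_{\cB}$. For polynomials $f,g$, the current is a polynomial in finitely many coefficients of $J$.

\begin{Lemma}\label{Lcur}
Let $p,f,g$ be real polynomials.\\
(a) We have
\[
\partial_pa_n=\tfrac12a_n\bigl(p(J)_{n+1,n+1}-p(J)_{nn}\bigr),\quad
\partial_p\,g(J)_{nn}=Q_n(p,g)-Q_{n-1}(p,g).
\]
The second formula also holds for $g=r_z$.\\
(b) $\partial_pQ_n(f,g)=\partial_fQ_n(p,g)$.
\end{Lemma}
\begin{proof}
Part (a) is read off from $\partial_pg(J)=[B_p,g(J)]$. For (b), take $n=0$ and write $f_{11},f_{12},\ldots$ for the blocks of $f(J)$ with respect to $P$, $1-P$. Then $Q(f,g)=\tr f_{12}g_{21}$. The diagonal blocks of $B_p$ are antisymmetric and do not contribute to the derivative, so
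\begin{gather*}
2\partial_pQ(f,g)=\Theta(p,f,g)+\Theta(p,g,f),\\
\Theta(p,f,g)=\tr\bigl((p_{12}f_{22}-f_{11}p_{12})g_{21}\bigr).
\end{gather*}
Now $\Theta$ is symmetric in $p,f$ because $p(J)$ and $f(J)$ commute, and it is symmetric in $p,g$ by transposition. Hence it is totally symmetric.
\end{proof}
The right-hand sides in (a) telescope, so each $\cJ(\gamma)$ is invariant under the maps $\varphi_p$.

Let $G(z)=(J-z)^{-1}$, and let $M(z)=\int r_z\,dR$ be the $2\times2$ block of $G(z)$ on the sites $0,1$. With $\sigma=\diag(1,-1)$, put
\[
N(z)=\sigma+2M(z)K=\begin{pmatrix}1-2a_0G_{01}&2a_0G_{00}\\-2a_0G_{11}&2a_0G_{01}-1\end{pmatrix}.
\]
This matrix lies in $V=\mathfrak{sl}_2(\C)$, which we equip with the bilinear form $\langle X,Y\rangle=\frac12\tr XY$. Given a real polynomial $p$, define
\begin{equation}\label{defC}
C(z)=\tfrac12\diag\bigl(p(J)_{00},-p(J)_{11}\bigr)-\frac1{4\pi i}\oint\frac{p(w)N(w)}{w-z}\,dw,
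\end{equation}
where we integrate over a large circle. This is a matrix polynomial in $z$ whose coefficients are real continuous functions on $\cJ_2$. By Lemma \ref{Lcur}(a), $\partial_pK=-(\tr C)K$, and thus
\begin{equation}\label{KC}
\partial_pK+C(z)^tK+KC(z)=0 .
\end{equation}

For $J\in\cJ_+$ and $z\in\C^+$, let $u^\pm$ be solutions of $Ju=zu$ that are square summable near $\pm\infty$. Write $\bu=(u_0,u_1)^t$. We choose $u^\pm$ holomorphic in $z$ and with Wronskian $(\bu^-)^tK\bu^+=1$, so that $G_{mn}=u^-_mu^+_n$ for $m\le n$. Along the flow of $p$, we let $u^\pm$ evolve by $\dot u=B_pu$. They remain solutions of the same kind \cite[Section 12.4]{Teschl}.

The following identities are of a familiar type; compare \cite{Rem} for (b) and \cite{DubYan} for (a).
\begin{Lemma}\label{LN}
Let $J\in\cJ_2$, and let $z\ne w$ lie outside $[-2,2]$.\\
(a) $\displaystyle Q(r_z,r_w)=\frac{\langle N(z),N(w)\rangle-1}{2(z-w)^2}$.\\
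(b) $\partial_pN(z)=[C(z),N(z)]$. If $J\in\cJ_+$ and $z\in\C^+$, then $N\bu^\pm=\pm\bu^\pm$ and $\dot\bu^\pm=C\bu^\pm$.\\
(c) $\langle C'(z),N(z)\rangle=Q(p,r_z)-\frac12p'(z)$.\\
(d) $Q(p,g)=\int g\,d\theta$, where $d\theta(s)=\tr\bigl(KC'(s)\,dR(s)\bigr)$.
\end{Lemma}
\begin{proof}
By continuity and analytic continuation, we may assume that $J\in\cJ_+$ and $z,w\in\C^+$. The formula for $G_{mn}$ gives $N\bu^\pm=\pm\bu^\pm$, so $N^2=1$. Since $[P,G]=-GKG$, the resolvent identity yields
\[
Q(r_z,r_w)=-\tfrac12\tr\bigl[(G(z)G(w)K)^2\bigr]=-\frac{\tr\bigl[(N(z)-N(w))^2\bigr]}{8(z-w)^2},
\]
and this is (a).

Let $p_z(s)=(p(s)-p(z))/(s-z)$. If $Ju=zu$, then $(J-z)(1-P)u=Ku$, so
\[
p(J)(1-P)u=p(z)(1-P)u+p_z(J)Ku .
\]
Together with $p(J)u=p(z)u$, this shows that
\begin{align*}
(B_pu)_0&=(p_z(J)Ku)_0+\tfrac12\bigl(p(J)_{00}-p(z)\bigr)u_0,\\
(B_pu)_1&=(p_z(J)Ku)_1+\tfrac12\bigl(p(z)-p(J)_{11}\bigr)u_1 .
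\end{align*}
The residue theorem identifies the right-hand sides as the components of $C(z)\bu$, and (b) follows. For later use, we record that the upper right entry of $C(z)$ is $a_0p_z(J)_{00}$.

To obtain (c), differentiate \eqref{defC}, and use (a) and the formula $p=-\frac1{2\pi i}\oint p(w)r_w\,dw$. Finally, $Q(p,g)$ is a finite linear combination of matrix elements of $g(J)$, so it equals $\int g\,d\theta$ for some signed measure $\theta$. By (c), the Borel transform of $\theta$ differs from $\tr(KC'(z)M(z))$ by a polynomial. So does the Borel transform of $\tr(KC'\,dR)$, and this proves (d).
\end{proof}

We now define the quadratic form that will turn out to be the average of $Q$. Let $I(\nu)=-\int\Phi_\nu\,d\nu$ be the logarithmic energy. If $\nu(\R)=0$ and $|\nu|$ has compact support and finite energy, then $I(\nu)=\int_0^\infty|\widehat\nu(y)|^2\,dy/y$. So $I(\nu)>0$ unless $\nu=0$, and
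\begin{equation}\label{Hhalf}
\Bigl|\int f\,d\nu\Bigr|\le c\,\|f\|_{H^{1/2}(\R)}\,I(\nu)^{1/2}\qquad(f\in C^1_c(\R)).
\end{equation}
If such a $\nu$ is supported by an interval $\Delta$, then scaling gives
\begin{equation}\label{Lip}
\Bigl|\int f\,d\nu\Bigr|\le c\,|\Delta|\,\sup\nolimits_\Delta|f'|\;I(\nu)^{1/2}.
\end{equation}
\begin{Definition}
For $\gamma\in\cL$, let $\cN_\gamma$ be the space of measures $d\nu=v\,dk$ with $v$ real and bounded and $\nu(\R)=0$. Give it the inner product norm
\[
\|\nu\|_\gamma^2=I(\nu)+\int\gamma v^2\,dk .
\]
For a bounded real Borel function $f$, put
\[
\cE_\gamma(f)=2\sup_{\nu\in\cN_\gamma}\Bigl(\int f\,d\nu-\|\nu\|_\gamma^2\Bigr)
=\frac12\sup_{\nu\ne0}\frac{(\int f\,d\nu)^2}{\|\nu\|_\gamma^2}.
\]
\end{Definition}
So $2\cE_\gamma(f)$ is the squared norm of the functional $\nu\mapsto\int f\,d\nu$. In particular, $\cE_\gamma$ is a quadratic form where it is finite, and we write $\cE_\gamma(f,g)$ for the associated bilinear form. By \eqref{Lip}, this form is bounded on $\cB$, uniformly in $\gamma$.

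\section{Time averages of currents}
\begin{Theorem}\label{TLLN}
Let $p,q$ be real polynomials. For every $J\in\cJ(\gamma)$,
\[
\lim_{T\to\infty}\frac1T\int_0^TQ(p,q;\varphi_{tp}J)\,dt=\cE_\gamma(p,q).
\]
Moreover, $\cE_\gamma(p,q)$ is a continuous function of $\gamma\in\cL$.
\end{Theorem}
We fix $p$ and write $z=\lambda+i\epsilon$, with $|\lambda|\le3$ and $0<\epsilon\le1/2$. The symbol $\lesssim$ hides constants that depend only on $p$. Put $\kappa_\nu(z)=\im\int r_z\,d\nu$ and $\kappa=\kappa_{dk}$. The average in the Theorem equals $\int q\,d\nu_T$, where $\nu_T$ is the time average of the measures $\theta$ from Lemma \ref{LN}(d). The $\nu_T$ have total mass zero and total variation $\lesssim1$.
\begin{Definition}
A triple $(\gamma,\nu,\beta)$ is \textit{$c$-admissible} if $\gamma\in\cL$, $\nu\in\cN_\gamma$, $|d\nu|\le c\,dk$, $\beta\in[-c,c]$, and, for all $0<\epsilon\le1/2$,
\begin{equation}\label{adm}
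\int_{-3}^3\Bigl|\gamma\kappa_\nu-\bigl(\Phi_\nu+\tfrac12\re p+\beta\bigr)\kappa\Bigr|(\lambda+i\epsilon)\,d\lambda\le c\,(1-\ln A)\,\epsilon^{1/3}.
\end{equation}
\end{Definition}
\begin{Lemma}\label{Ladm}
There is a $c=c(p)$ with the following property. If $J\in\cJ(\gamma)$ and $\nu$ is a limit point of $\nu_T$ as $T\to\infty$, then $(\gamma,\nu,\beta)$ is $c$-admissible for some $\beta$.
\end{Lemma}
Let us first see how the Theorem follows from this.
\begin{proof}[Proof of Theorem \ref{TLLN}]
Let $(\gamma,\nu,\beta)$ be admissible, with $d\nu=v\,dk$, and let $W$ denote either $\gamma$ or $\Phi_\nu$. Then $W$ is locally bounded, it grows at most logarithmically, and $W(s+i\epsilon)\to W(s)$ for every $s\in\R$. The Poisson integral of $W(\cdot+i\epsilon)$ at $s+i\epsilon$ equals $W(s+2i\epsilon)$. Hence, for $\psi\in C_c(-3,3)$,
\[
\frac1\pi\int\frac{\epsilon\,\psi(\lambda)W(\lambda+i\epsilon)}{(s-\lambda)^2+\epsilon^2}\,d\lambda\to\psi(s)W(s)
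\]
pointwise and boundedly on $[-2,2]$ as $\epsilon\to0$. Test the function in \eqref{adm} against $\psi$ and use Fubini's Theorem. This gives the \textit{equation of state}
\begin{equation}\label{eos}
\gamma v-\Phi_\nu=\tfrac12p+\beta\qquad dk\textrm{-almost everywhere}.
\end{equation}
Integrating \eqref{eos} against $\nu'\in\cN_\gamma$, we see that $2\nu$ represents the functional $\nu'\mapsto\int p\,d\nu'$. Therefore $\int q\,d\nu=\cE_\gamma(p,q)$, and Lemma \ref{Ladm} gives the first claim.

The set of $c$-admissible triples is closed, and $(\nu,\beta)$ varies over a compact set. By Lemma \ref{Ladm}, every finite gap $\gamma_E$ is part of such a triple, so by density, every $\gamma\in\cL$ is. Now suppose that $\gamma_n\to\gamma$, and pick admissible triples $(\gamma_n,\nu_n,\beta_n)$. All their limit points are admissible, so $\cE_{\gamma_n}(p,q)=\int q\,d\nu_n\to\cE_\gamma(p,q)$.
\end{proof}

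To prove Lemma \ref{Ladm}, we introduce two functions on space-time, a primitive $X$ of the Lyapunov exponent and a primitive $Y$ of the density of states. We will show that they have almost the same level curves.

Fix $J\in\cJ(\gamma)$ and $z$, and evaluate all quantities at $\varphi_{tp}J$. For $n\in\Z$, let
\[
L_-(n,t)=\sum_{j\le n}|u_j^-|^2,\qquad L_+(n,t)=\sum_{j>n}|u_j^+|^2 .
\]
Green's identity says that
\begin{equation}\label{Green}
\epsilon L_\mp(n,t)=\pm a_n\im\bigl(\overline{u_n^\mp}\,u_{n+1}^\mp\bigr).
\end{equation}
By Lemma \ref{Lcur}(a), there is a function $Y$ with $Y(0,0)=0$ and
\[
Y(n,t)-Y(n-1,t)=\im G_{nn}(z),\qquad \partial_tY(n,t)=\im Q_n(p,r_z).
\]
Extend $L_\pm$ and $Y$ from $n\in\Z$ to $x\in\R$ by linear interpolation, as is done for norms of solutions in \cite{JitLas}, and put
\[
X=\tfrac14\ln(L_-/L_+).
\]
Both $X$ and $Y$ are locally Lipschitz functions that increase with $x$, and $\epsilon/36\le Y_x\le1/\epsilon$.

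\begin{Lemma}\label{LJac}
For $n-1<x<n$, we have
\[
|X_tY_x-X_xY_t|\lesssim e_nX_x,\qquad e_n=\int\frac{\epsilon}{|s-z|}\,d(\rho_{n-1}+\rho_n+\rho_{n+1})(s).
\]
Moreover, $X(n,t)-X(n-1,t)\le\frac12\ln\bigl(44/(a_{n-1}a_n)\bigr)$.
\end{Lemma}
\begin{proof}
Let $h=4\epsilon L_+L_-$, so that $h\,dX=\epsilon(L_+\,dL_--L_-\,dL_+)$. Since $\im G=\epsilon GG^*$,
\[
hX_x=\epsilon\bigl(L_+|u_n^-|^2+L_-|u_n^+|^2\bigr)=\epsilon\sum_j|G_{nj}|^2=Y_x .
\]
So the first claim will follow if we show that $|hX_t-Y_t|\lesssim e_n$.

We begin with an integer $x$, which we can take to be $0$. By \eqref{Green}, $2i\epsilon L_\mp=\pm(\bu^\mp)^*K\bu^\mp$. Differentiate, and use \eqref{KC} at $\overline z$. This gives
\[
\dot L_\mp=\pm(\bu^\mp)^*\Lambda\bu^\mp,\qquad\Lambda=K\,\frac{C(z)-C(\overline z)}{z-\overline z}.
\]
The identity $\im G=\epsilon GG^*$ also shows that
\[
\im M=\epsilon L_-\,\bu^+(\bu^+)^*+\epsilon L_+\,\bu^-(\bu^-)^* .
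\]
Hence $hX_t=\tr(\Lambda\im M)$, and by Lemma \ref{LN}(d),
\[
hX_t-Y_t=\int\frac{\epsilon}{|s-z|^2}\tr\bigl((\Lambda-KC'(s))\,dR(s)\bigr).
\]
Now $\Lambda$ is the average of $KC'$ over the segment from $\overline z$ to $z$, so $\|\Lambda-KC'(s)\|\lesssim|s-z|$. The entries of $R$ are dominated by $\rho_0+\rho_1$. This proves the required bound at $x=n-1$ and $x=n$.

At $x=n-1+\alpha$ with $0<\alpha<1$, the function $hX_t$ differs from the linear interpolation of its values at the endpoints by
\begin{multline*}
\epsilon\alpha(1-\alpha)\bigl(|u_n^+|^2\partial_t|u_n^-|^2-|u_n^-|^2\partial_t|u_n^+|^2\bigr)\\
=2\epsilon\alpha(1-\alpha)\re\bigl[\overline{G_{nn}}\,(u_n^+\dot u_n^--u_n^-\dot u_n^+)\bigr].
\end{multline*}
From the upper right entry of $C$ and the Wronskian, we find that $u_n^+\dot u_n^--u_n^-\dot u_n^+=-p_z(J)_{nn}$. So this difference is $\lesssim\epsilon|G_{nn}|\le e_n$ in absolute value, and the first claim follows.

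Since $|z|\le4$, the difference equation gives $a_{n-1}^2L_-(n)\le44L_-(n-1)$ and $a_n^2L_+(n-1)\le44L_+(n)$. This is the second claim.
\end{proof}

\begin{Lemma}\label{Lasy}
(a) $X(x,0)=\gamma(z)x+o(|x|)$ and $Y(x,0)=\kappa(z)x+o(|x|)$ as $|x|\to\infty$.\\
(b) $Y(0,T)=T\kappa_{\nu_T}(z)$, and
\[
X(0,T)=T\bigl(\Phi_{\nu_T}(z)+\tfrac12\re p(z)+\beta_T\bigr)+O(1)
\]
as $T\to\infty$. Here, $\beta_T$ does not depend on $z$, and $|\beta_T|\lesssim1$.
\end{Lemma}
\begin{proof}
In this proof, the constants implied by $\asymp$ and $O(1)$ may depend on $z$. The Borel transform of any probability measure on $[-2,2]$ has absolute value $\asymp1$. This applies to $G_{nn}=u_n^-u_n^+$ and to the half line $m$ functions
\[
m_+(n)=-\frac{u^+_{n+1}}{a_nu_n^+},\qquad m_-(n)=-\frac{u_n^-}{a_nu^-_{n+1}} .
\]
By \eqref{Green}, $\epsilon L_-(n-1)\le2L_-(n-1)^{1/2}|u_n^-|$, so $L_-(n)\asymp|u_n^-|^2$. In the same way, $L_+(n)\asymp|u_{n+1}^+|^2\asymp a_n^2|u_n^-|^{-2}$. Thus
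\begin{equation}\label{Xu}
X(n,t)=\ln|u_n^-|-\tfrac12\ln a_n+O(1).
\end{equation}

(a) The statement about $Y$ is immediate, and the one about $X$ is the Thouless formula. Indeed, if $J'$ is the restriction of $J$ to the sites $l,\ldots,n$ and $g=((J'-z)^{-1})_{ll}$, then Cramer's rule gives
\[
a_l\cdots a_n\,|u^-_{n+1}/u^-_l|=|\det(J'-z)|\,\bigl|1-a_{l-1}^2m_-(l-1)g\bigr| .
\]
The last factor is $\asymp1$ because $\im(1/g)\le-\epsilon$ and $\im m_->0$. Furthermore, $\ln|\det(J'-z)|=\sum_{j=l}^n\Phi_{\rho_j}(z)+o(n-l)$, by polynomial approximation. Now use \eqref{Xu} and the definition of $\cJ(\gamma)$, which also implies that $\ln a_n=o(|n|)$.

(b) The statement about $Y$ holds by definition. Let $\zeta=(\partial_z\bu^-)^tK\bu^+$. By \eqref{KC}, $\dot\zeta=(C'\bu^-)^tK\bu^+$. This is the coefficient of $\bu^-$ when $C'\bu^-$ is expanded in the basis $\bu^\pm$. Since $\tr C'=0$, Lemma \ref{LN} gives
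\[
\dot\zeta=\tfrac12\tr\bigl(C'(1-N)\bigr)=\tfrac12p'(z)-Q(p,r_z).
\]
On the other hand, $\zeta=\partial_z\ln u_0^-+G_{00}\,\partial_z(1/m_-(0))$, and the last term is bounded in $t$, locally uniformly in $z\in\C^+$. Therefore
\[
\partial_z\ln u_0^-(z,T)=T\Bigl(\tfrac12p'(z)-\int r_z\,d\nu_T\Bigr)+O(1).
\]
Integrate from $i$ to $z$, take real parts, and use \eqref{Xu}. We obtain the asserted formula, with
\[
\beta_T=\frac1T\Bigl[\ln|u_0^-(i,t)|-\tfrac12\ln a_0(t)\Bigr]_{t=0}^{t=T}-\Phi_{\nu_T}(i)-\tfrac12\re p(i).
\]
We have $|\dot a_0/a_0|\lesssim1$. We also have $|\dot u_0^-/u_0^-|\lesssim1$ at $z=i$, because the upper right entry of $C$ contains the factor $a_0$ and $a_0u_1^-/u_0^-=-1/m_-(0)$. Hence $|\beta_T|\lesssim1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Ladm}]
We work with a sequence $T\to\infty$ on which $\nu_T\to\nu$ and $\beta_T\to\beta$. For now, $z$ is fixed.

We first show that the level curves of $Y$ move with bounded speed. By Lemma \ref{LN}(d), $|Y_t(x,t)|\lesssim\int_{x-2}^{x+2}Y_x$. So the convolution $\widetilde Y$ of $Y$ with $\frac12e^{-|x|}$ satisfies $|\widetilde Y_t|\le c_0\widetilde Y_x$, with $c_0=c_0(p)$. Also, $|\widetilde Y-Y|\le1/\epsilon$. Together with Lemma \ref{Lasy}(a), this gives
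\begin{equation}\label{speed}
|Y(x,t)-\kappa x|\le c_0\kappa T+o(T+|x|)\qquad(0\le t\le T).
\end{equation}
For $x=0$, we learn that $|\kappa_\nu(z)|\le c_0\kappa(z)$. Since $z$ is arbitrary, $|d\nu|\le c_0\,dk$.

The map $(x,t)\mapsto(Y(x,t),t)$ is bi-Lipschitz, so we can write $X(x,t)=\chi(Y(x,t),t)$. The function $\chi(y,t)$ is locally Lipschitz and increases with $y$, and $\chi_t=(X_tY_x-X_xY_t)/Y_x$ almost everywhere. By \eqref{speed}, if $T$ is large, then the region $|y|\le(c_0+2)\kappa T$, $0\le t\le T$ corresponds to points with $|x|\le(2c_0+3)T$. Lemma \ref{LJac} thus shows that
\begin{equation}\label{chi}
\int_{|y|\le(c_0+2)\kappa T}|\chi(y,T)-\chi(y,0)|\,dy\lesssim T^2\eta_T(z),
\end{equation}
where
\[
\eta_T(z)=\frac1{T^2}\int_0^T\sum_{|n|\le(2c_0+4)T}e_n\ln\frac{44}{a_{n-1}a_n}\,dt .
\]
Now $\int_{-3}^3e_n\,d\lambda\lesssim\epsilon\ln(1/\epsilon)$. The sum of the logarithms is $\lesssim(1-\ln A)T$ at $t=0$ if $T$ is large, and by Lemma \ref{Lcur}(a), it changes at a rate $\lesssim1$. So by Fatou's Lemma, $\eta=\liminf\eta_T$ satisfies
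\begin{equation}\label{eta}
\int_{-3}^3\eta(\lambda+i\epsilon)\,d\lambda\lesssim(1-\ln A)\,\epsilon\ln(1/\epsilon).
\end{equation}

Let $y_T=Y(0,T)$ and $0<\delta\le1$. By monotonicity, $X(0,T)=\chi(y_T,T)$ lies between the averages of $\chi(\cdot,T)$ over $[y_T-\delta\kappa T,y_T]$ and $[y_T,y_T+\delta\kappa T]$. For large $T$, both intervals are in the range covered by \eqref{chi}, and on this range, $\chi(y,0)=\gamma y/\kappa+o(T)$, by Lemma \ref{Lasy}(a). Hence
\[
\frac1T\bigl|\kappa X(0,T)-\gamma Y(0,T)\bigr|\lesssim\delta\gamma\kappa+\frac{\eta_T}{\delta}+o(1).
\]
By Lemma \ref{Lasy}(b), the integrand of \eqref{adm} is therefore $\lesssim\delta\gamma\kappa+\eta/\delta$. We have $\gamma(z)\le\ln(6/A)$ and $\int\kappa\,d\lambda\le\pi$. Take $\delta=\epsilon^{1/2}$ and use \eqref{eta} to obtain \eqref{adm}.
\end{proof}

By Lemma \ref{Lcur}(b), a matrix of currents is a Jacobian matrix with respect to the times of the hierarchy. This lets us pass from currents to their determinants.
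\begin{Definition}
A measure $\mu$ on $\cJ_2$ is \textit{$\gamma$-determinantal} if it is Toda invariant and
\begin{equation}\label{Wick}
\int\det\bigl[Q(p_i,q_j)\bigr]_{i,j=1}^m\,d\mu=\det\bigl[\cE_\gamma(p_i,q_j)\bigr]_{i,j=1}^m
\end{equation}
for all $m\ge1$ and all real polynomials $p_i,q_j$.
\end{Definition}
\begin{Corollary}\label{Cdet}
(a) If $J\in\cJ(\gamma)$, then, as $t\to\infty$,
\[
\det\bigl[Q(p_i,q_j;\varphi_{tf_\xi}J)\bigr]\to\det\bigl[\cE_\gamma(p_i,q_j)\bigr]
\]
in the weak-$*$ topology of $L^\infty(\Xi)$.\\
(b) Every Toda invariant measure $\mu$ with $\mu(\cJ(\gamma))=1$ is $\gamma$-determinantal.
\end{Corollary}
\begin{proof}
By Lemma \ref{Lcur}(b), the function $\Psi_q(f)=\int_0^1Q(f,q;\varphi_{sf}J)\,ds$ has the directional derivative $Q(p,q;\varphi_fJ)$ in the direction $p$. This holds for polynomials $f$ and then, by continuity, for all $f\in\cB$. So the functions $t^{-1}\Psi_q(tf)$ are uniformly Lipschitz on $\cB$. By Theorem \ref{TLLN}, they converge to $\cE_\gamma(f,q)$ for polynomials $f$, hence for all $f\in\cB$.

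Take $d\ge\max\deg p_i$, fix the $\xi_l$ with $l>d$, and consider the maps
\[
(\xi_1,\ldots,\xi_d)\mapsto\bigl(t^{-1}\Psi_{q_j}(tf_\xi)\bigr)_{j=1}^m .
\]
If uniformly Lipschitz maps converge, then all minors of their Jacobian matrices converge weak-$*$ in $L^\infty$ to those of the limit \cite[Theorem 8.20]{Dac}. This gives the convergence in (a) against test functions of $\xi_1,\ldots,\xi_d$, and as $d$ varies, these are dense in $L^1(\Xi)$. For (b), integrate (a) with respect to $d\xi\,d\mu(J)$.
\end{proof}

\section{Uniqueness of invariant measures}
\begin{Theorem}\label{Trig}
Let $\mu,\mu'$ be Toda invariant measures on $\cJ_2$, with $\mu(\cJ_+)=1$. Suppose that each determinant $\det[Q(p_i,q_j)]$ has the same integral with respect to $\mu$ and $\mu'$. Then $\mu=\mu'$.
\end{Theorem}
We will reduce this to a problem in finite-dimensional linear algebra. The group $SL_2(\C)$ acts on $V$ by conjugation. Let $V_n$ be the space of invariant tensors in $V^{\otimes n}$; its dual is the space of invariant $n$-linear forms on $V$. For $z=(z_1,\ldots,z_n)\in(2,\infty)^n$, define $\tau_\mu(z)\in V_n$ by requiring that
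\[
F(\tau_\mu(z))=\int F\bigl(N(z_1),\ldots,N(z_n)\bigr)\,d\mu
\]
for all invariant forms $F$. Let $c_{ij}:V^{\otimes n}\to V^{\otimes(n-1)}$ be the map that acts on $X_1\otimes\cdots\otimes X_n$ by replacing $X_j$ with $[X_i,X_j]$ and then deleting the $i$th factor. For distinct $z_i$, put
\[
Z_i(z)=\sum_{j\ne i}\frac{c_{ij}}{z_i-z_j},\qquad\cK(z)=V_n\cap\bigcap_{i=1}^n\ker Z_i(z).
\]
\begin{Lemma}\label{Lker}
If $\mu$ is Toda invariant, then $\tau_\mu(z)\in\cK(z)$.
\end{Lemma}
\begin{proof}
Fix $i$, and evaluate an invariant $(n-1)$-linear form $F$ on the matrices $N(z_j)$, $j\ne i$. The derivative $\partial_p$ of this function has integral zero. We compute it from Lemma \ref{LN}(b) and \eqref{defC}. The first term of \eqref{defC} does not depend on $z$, so it drops out by the invariance of $F$. Thus $\oint p(w)\psi(w)\,dw=0$ for all $p$, where
\[
\psi(w)=\sum_{j\ne i}\frac1{w-z_j}\int F\bigl(\ldots,[N(w),N(z_j)],\ldots\bigr)\,d\mu .
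\]
This function is holomorphic off $[-2,2]$ and vanishes at infinity, so $\psi\equiv0$. For $w=z_i$, this says that $F(Z_i\tau_\mu)=0$. Since $Z_i\tau_\mu\in V_{n-1}$ and $F$ was arbitrary, $Z_i\tau_\mu=0$.
\end{proof}
A \textit{Dyck path} of length $n$ is a sequence of integers $s_0,\ldots,s_n\ge0$ with $s_0=s_n=0$ and $|s_i-s_{i-1}|=1$. Let $d_n$ be the number of these paths. So $d_n=0$ for odd $n$.
\begin{Lemma}\label{Ldim}
We have $\dim\cK(z)\le d_n$ for a dense set of $z\in(2,\infty)^n$.
\end{Lemma}
\begin{proof}
The $Z_i$ are rational in $z$, so it suffices to find one such point. Take $z_j=y^j$ and let $y\to\infty$. Then $z_iZ_i(z)\to Z_i^\infty=\sum_{j<i}c_{ij}$. Since rank is lower semicontinuous, it is enough to show that the common kernel of the $Z_i^\infty$ in $V_n$ has dimension $d_n$.

Let $W_s$ be the irreducible representation of dimension $2s+1$, so $V=W_1$. By the Clebsch-Gordan formula,
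\[
W_0\otimes V=W_1,\qquad W_s\otimes V=W_{s-1}\oplus W_s\oplus W_{s+1}\quad(s\ge1).
\]
Apply this to one factor after the other. We obtain a basis of $V_n$ that is labeled by paths $0=s_0,s_1,\ldots,s_n=0$, where $W_{s_i}$ is the type of the first $i$ factors. The steps are $0,\pm1$, and there is no horizontal step at height $0$.

The map $Z_i^\infty$ lets the $i$th factor act on the first $i-1$ factors as an element of the Lie algebra, and it leaves the later factors alone. The action $W_s\otimes V\to W_s$ is equivariant, and it is non-zero for $s\ge1$. So it is injective on the summand $W_s$ and zero on the other summands. Hence $V_n\cap\ker Z_i^\infty$ is spanned by the basis vectors with $s_i\ne s_{i-1}$, and the common kernel is spanned by the Dyck paths.
\end{proof}
Next, we need to know that the finite gap tori provide enough elements of $\cK(z)$.
\begin{Lemma}\label{LZar}
Let $z_1,\ldots,z_n>2$ be distinct. If a polynomial $\Pi$ on the symmetric $n\times n$ matrices vanishes at $[\cE_{\gamma_E}(r_{z_i},r_{z_j})]$ for all finite gap sets $E$, then $\Pi=0$.
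\end{Lemma}
\begin{proof}
Fix $x_0<\ldots<x_n$ in $(-2,2)$ and $s_0,\ldots,s_n>0$. For large $y$, let $E=\bigcup E_l$, where $E_l$ is the interval with center $x_l$ and capacity $e^{-ys_l}$. Then $\delta=\max|E_l|$ is exponentially small in $y$. On $E_l$, the measures $\omega_E$ and $\omega_{E_l}$ are bounded by multiples of each other. So $\cN_{\gamma_E}$ consists of the measures
\[
\nu=\sum_{l=0}^n(m_l\omega_{E_l}+\nu_l),\qquad\sum m_l=0,\quad\nu_l\in\cN_{\gamma_{E_l}},
\]
and their squared norm is $I(\nu)$. Put $\lambda_{lj}=\ln|x_l-x_j|$ and
\[
H(m)=\sum_lys_lm_l^2-\sum_{l\ne j}\lambda_{lj}m_lm_j .
\]
Then $H(m)\ge|m|^2$ for large $y$. The mutual energy of $\omega_{E_l}$ and $\nu_l$ is zero. We estimate the interactions between different intervals with the help of \eqref{Lip} and find that, for smooth $f$,
\begin{gather*}
I(\nu)=(1+O(\delta))\Bigl(H(m)+\sum I(\nu_l)\Bigr),\\
\int f\,d\nu=\sum m_lf(x_l)+O\bigl(\delta I(\nu)^{1/2}\bigr).
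\end{gather*}
Eliminate $m_0$ and view $H$ as a symmetric $n\times n$ matrix. It follows that
\[
[\cE_{\gamma_E}(r_{z_i},r_{z_j})]=\tfrac12F^tH^{-1}F+O(\delta),\qquad F_{li}=r_{z_i}(x_l)-r_{z_i}(x_0).
\]
Up to non-zero factors in its rows and columns, $F$ is a Cauchy matrix, so it is invertible.

Now $\Pi(\frac12F^tH^{-1}F)$ is a rational function of $y$ that is exponentially small, so it vanishes identically. Set $y=1$ and multiply by a power of $\det H$. We obtain a polynomial in the $s_l$ and the $\lambda_{lj}$, $l<j$, with coefficients that are rational in $x$, and it vanishes when $\lambda_{lj}=\ln(x_j-x_l)$. Continue this identity analytically in $x$. If $x_l$ runs through a loop that encircles $x_j$ and none of the other points, then $\lambda_{lj}$ changes by $2\pi i$ and nothing else changes. So for fixed $x$, our polynomial vanishes for all $\lambda$ from a translate of the lattice $(2\pi i\Z)^{n(n+1)/2}$, and thus for all $\lambda$ and $s$. Every symmetric matrix $H$ arises from some $\lambda,s$, so $\Pi=0$.
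\end{proof}

\begin{proof}[Proof of Theorem \ref{Trig}]
We first show that $\tau_\mu(z)=\tau_{\mu'}(z)$ for all $n$ and $z$. By continuity, we may assume that $z$ is as in Lemma \ref{Ldim}. For odd $n$, both tensors are then zero, so let $n$ be even.

Label a Dyck path by the set $U\subset\{1,\ldots,n\}$ of its upward steps, and let $\Delta_U(y)=\det[y_{ij}]_{i\in U,\,j\notin U}$ for a symmetric matrix $y$. These $d_n$ polynomials are linearly independent. Indeed, we can pair each $i\in U$ with its own later index $j\notin U$, and the corresponding monomial $\prod y_{ij}$ occurs in $\Delta_U$. If it also occurs in $\Delta_{U'}$ with $U'\ne U$, then $U'$ contains exactly one index from each pair, so the sum of its elements exceeds that of $U$. The system is thus triangular.

Consider the invariant forms
\[
D_U(X_1,\ldots,X_n)=\det\Bigl[\frac{\langle X_i,X_j\rangle}{(z_i-z_j)^2}\Bigr]_{i\in U,\,j\notin U}.
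\]
By Lemma \ref{LN}(a),
\[
D_U(\tau_\mu(z))=\int\Delta_U\bigl(2Q(r_{z_i},r_{z_j})+(z_i-z_j)^{-2}\bigr)\,d\mu .
\]
The integrand is a constant plus a linear combination of minors of $[Q(r_{z_i},r_{z_j})]$. Since $r_{z_i}\in\cB$, both our hypothesis and \eqref{Wick} extend to these minors. So, first of all, $D_U(\tau_\mu(z))=D_U(\tau_{\mu'}(z))$. Second, Corollary \ref{Cdet}(b) applies to the Haar measures and gives
\[
D_U(\tau_{\mu_E}(z))=\Delta_U\bigl(2\cE_{\gamma_E}(r_{z_i},r_{z_j})+(z_i-z_j)^{-2}\bigr).
\]
By Lemmas \ref{Lker} and \ref{LZar}, the $d_n$ functionals $D_U$ are therefore linearly independent on $\cK(z)$. As $\dim\cK(z)\le d_n$, they separate the points of this space, and it follows that $\tau_\mu(z)=\tau_{\mu'}(z)$.

Let $\iota:\cJ_2\to\R^{\N}$ be the continuous map whose components are
\[
\langle N(z),N(w)\rangle,\qquad\langle N(z),[N(w),N(w')]\rangle,
\]
with rational $z,w,w'>2$. Products of invariant forms are invariant forms, so the image measures $\iota\mu$ and $\iota\mu'$ have the same moments. They are compactly supported, hence equal.

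We have $N(w)=\sigma-2K/w+O(w^{-2})$. So $\iota(J)$ determines $\langle K,K\rangle=-a_0^2$, as well as the products of $N(z)$ with $\sigma$, $K$, $[\sigma,K]$. If $a_0>0$, then these three matrices form a basis of $V$, so $\iota(J)$ determines $M(z)$. The diagonal entries of $M(z)^{-1}$ are $1/m_\mp(0)$, and the $m$ functions determine the coefficients on each half line, up to and including the first $a_n$ that vanishes. We conclude that if $J\in\cJ_+$, $J'\in\cJ_2$, and $\iota(J)=\iota(J')$, then $J=J'$. Thus $\mu$ and $\mu'$ agree on all compact subsets of $\cJ_+$. Since $\mu(\cJ_+)=1$, they are equal.
\end{proof}

\section{Limits of Haar measures}
\begin{Proposition}\label{Pex}
For every $\gamma\in\cL$, there is a shift invariant, $\gamma$-determinantal measure $\mu$ with $\mu(\cJ(\gamma))=1$.
\end{Proposition}
The candidate is a limit of Haar measures. The difficulty is that its ergodic components might have Lyapunov exponents other than $\gamma$. We rule this out by showing that $\cE_\gamma$ cannot be an average of other forms $\cE_{\gamma'}$. The test functions will be built from $\gamma$ itself, which may be discontinuous on $\R$, so we need the following approximation.
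\begin{Lemma}\label{Lapp}
Let $\gamma\in\cL$, let $g$ be real and smooth, and put $f=g\gamma$. There are real polynomials $p_n$ such that $p_n\to f$ pointwise and boundedly on $[-2,2]$ and $\sup_{\gamma'\in\cL}\cE_{\gamma'}(f-p_n)\to0$.
\end{Lemma}
\begin{proof}
We may assume that $g\in C_c^\infty(\R)$. The functions $f_\epsilon=g\,\gamma(\cdot+i\epsilon)$ converge to $f$ pointwise and boundedly. The Fourier transform of $\gamma(\cdot+i\epsilon)-\gamma(\cdot+i\delta)$ is
\[
\pi\,\widehat{dk}(y)\,\frac{e^{-\delta|y|}-e^{-\epsilon|y|}}{|y|},
\]
and $\int_{|y|>1}|\widehat{dk}(y)|^2\,dy/|y|<\infty$ because $dk$ has finite energy. So $f_\epsilon$ is Cauchy in $H^{1/2}(\R)$ as $\epsilon\to0$. Apply \eqref{Hhalf} to $f_\delta-f_\epsilon$ and send $\delta\to0$. This shows that $\cE_{\gamma'}(f-f_\epsilon)\to0$, uniformly in $\gamma'$. Finally, approximate $f_\epsilon$ by polynomials in $C^1[-2,2]$ and use \eqref{Lip}.
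\end{proof}
\begin{proof}[Proof of Proposition \ref{Pex}]
Choose finite gap sets with $\gamma_{E_n}\to\gamma$, and pass to a subsequence so that $\mu_{E_n}\to\mu$. Then $\mu$ is shift invariant. It is $\gamma$-determinantal, by Corollary \ref{Cdet}(b) and the continuity statement of Theorem \ref{TLLN}.

Since $\ln a_0$ is upper semicontinuous, $\int\ln a_0\,d\mu\ge\ln A$. So almost every $J$ has a Lyapunov exponent $\gamma_J\in\cL$, with data $(A_J,dk_J)$, say. As $\rho_0$ depends continuously on $J$, we have
\begin{equation}\label{bary}
\int dk_J\,d\mu(J)=dk,\qquad\int\ln A_J\,d\mu(J)\ge\ln A .
\end{equation}
By \eqref{Wick} with $m=1$, Toda invariance, and Theorem \ref{TLLN},
\begin{equation}\label{mix}
\cE_\gamma(f)=\int\cE_{\gamma_J}(f)\,d\mu(J)
\end{equation}
for polynomials $f$. Lemma \ref{Lapp} extends this to $f=g\gamma$, and it also shows that $\cE_{\gamma'}(g\gamma)$ is continuous in $\gamma'$.

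For $\gamma'\in\cL$, with density of states $dk'$, and $t\in\R$, put
\[
\mathcal F(\gamma',t)=\cE_{\gamma'}\bigl(\gamma(x)\cos tx\bigr)+\cE_{\gamma'}\bigl(\gamma(x)\sin tx\bigr).
\]
Since $I(\nu)\ge0$ and $2g\gamma v-2\gamma v^2\le\frac12g^2\gamma$, we have
\begin{equation}\label{upper}
\mathcal F(\gamma,t)\le\frac12\int\gamma\,dk .
\end{equation}
For a lower bound, fix a bounded real $v$ and let $c_t=\int v(x)e^{itx}\,dk'(x)$. Use the real and imaginary parts of $(v(x)e^{itx}-c_t)\,dk'(x)$ as test measures. This gives
\begin{multline*}
\mathcal F(\gamma',t)\ge2\int(\gamma v-\gamma'v^2)\,dk'-O(|c_t|)\\
+2\iint\cos\bigl(t(x-y)\bigr)\ln|x-y|\,v(x)v(y)\,dk'(x)\,dk'(y).
\end{multline*}
The measure $dk'$ has no atoms and finite energy. So by Wiener's Theorem and dominated convergence, the last two terms tend to zero in Ces\`aro mean. With $v=\frac12\gamma/(\gamma'+\eta)$, $\eta>0$, we obtain
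\[
\liminf_{T\to\infty}\frac1T\int_0^T\mathcal F(\gamma',t)\,dt\ge\frac12\int\frac{\gamma^2}{\gamma'+\eta}\,dk' .
\]
Now \eqref{mix}, \eqref{upper}, and Fatou's Lemma show that
\[
\iint\frac{\gamma^2}{\gamma_J+\eta}\,dk_J\,d\mu\le\int\gamma\,dk .
\]
We complete the square, and we use \eqref{bary} and the identity $\int\gamma\,dk=-\ln A-I(dk)$, together with its analog for $\gamma_J$. This yields
\begin{align*}
\iint\frac{(\gamma-\gamma_J-\eta)^2}{\gamma_J+\eta}\,dk_J\,d\mu
&\le\eta+\iint\gamma_J\,dk_J\,d\mu-\int\gamma\,dk\\
&\le\eta+I(dk)-\int I(dk_J)\,d\mu\\
&=\eta-\int I(dk_J-dk)\,d\mu .
\end{align*}
Let $\eta\to0$. First of all, it follows that $dk_J=dk$ almost surely. Then $\gamma-\gamma_J$ is the constant $\ln(A_J/A)$, and Fatou's Lemma, applied to the left-hand side, shows that this constant is zero almost surely. So $\mu(\cJ(\gamma))=1$.
\end{proof}

\section{Unique ergodicity}
We can now prove the main results.
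\begin{Theorem}\label{TUE}
For every $\gamma\in\cL$, there is exactly one Toda invariant measure $\mu_\gamma$ with $\mu_\gamma(\cJ(\gamma))=1$. It is shift invariant, it is ergodic for the Toda hierarchy, and it is the only $\gamma$-determinantal measure on $\cJ_2$.

The map $\gamma\mapsto\mu_\gamma$ is continuous. In particular, if $E_n\subset[-2,2]$ are any finite gap sets with $\capa E_n\to A>0$ and $d\omega_{E_n}\to dk$, then $\mu_{E_n}\to\mu_\gamma$, where $\gamma=-\ln A+\Phi_{dk}$.
\end{Theorem}
\begin{proof}
Let $\mu_\gamma$ be the measure from Proposition \ref{Pex}. By Theorem \ref{Trig}, it is the only $\gamma$-determinantal measure on $\cJ_2$. By Corollary \ref{Cdet}(b), it is then also the only Toda invariant measure on $\cJ(\gamma)$. It is ergodic because its normalized restriction to an invariant set of positive measure is again such a measure.

If $\gamma_n\to\gamma$, then the continuity statement of Theorem \ref{TLLN} shows that every limit point of $\mu_{\gamma_n}$ is $\gamma$-determinantal. Hence $\mu_{\gamma_n}\to\mu_\gamma$. Finally, $\mu_{\gamma_E}=\mu_E$, by uniqueness.
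\end{proof}
For example, every compact set $E\subset[-2,2]$ of positive capacity acquires a canonical substitute for Haar measure in this way, even if $E$ has Lebesgue measure zero. It is the limit of $\mu_{E_n}$ for any finite gap sets $E_n$ that decrease to $E$. We also note in passing that almost every shift ergodic component of $\mu_\gamma$ has Lyapunov exponent $\gamma$; the existence of such ergodic measures was asked about in \cite[Section 9]{HR}.

\begin{Theorem}\label{TEQ}
Let $J\in\cJ(\gamma)$ and $F\in C(\cJ_2)$. Then:\\
(a) $\displaystyle\lim_{t\to\infty}\int_\Xi F(\varphi_{tf_\xi}J)\,d\xi=\int F\,d\mu_\gamma$;\\
(b) $\displaystyle\lim_{T\to\infty}\int_\Xi\Bigl|\frac1T\int_0^TF(\varphi_{tf_\xi}J)\,dt-\int F\,d\mu_\gamma\Bigr|\,d\xi=0$.
\end{Theorem}
In particular, the closure of the Toda orbit of $J$ contains the support of $\mu_\gamma$. There are no exceptional matrices $J$ here. Exceptional flows cannot be avoided, because a single flow may have periodic orbits on a finite gap torus of high dimension.
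\begin{proof}
Let $w$ be a probability density on $\Xi$, and consider the law of $\varphi_{tf_\xi}J$ under $w\,d\xi$. Applying $\varphi_p$ amounts to translating finitely many coordinates $\xi_j$ by $O(1/t)$. So every limit point of these laws is Toda invariant. By Corollary \ref{Cdet}(a), it is $\gamma$-determinantal, and thus it equals $\mu_\gamma$. This proves (a). Since $w$ was arbitrary, it also shows that the joint law of $(\xi,\varphi_{tf_\xi}J)$ under $d\xi$ converges to $d\xi\otimes\mu_\gamma$.

For (b), assume that $\int F\,d\mu_\gamma=0$, and put
\[
F_L(\xi,J')=\frac1L\int_0^LF(\varphi_{sf_\xi}J')\,ds .
\]
This function is continuous on $\Xi\times\cJ_2$. If we replace $F$ by $F_L(\xi,\cdot)$ in the time average, the error is $O(L/T)$. So for every $L$, the $\limsup$ of the expression in (b) is at most $\iint|F_L|\,d\xi\,d\mu_\gamma$.

It remains to show that this tends to zero as $L\to\infty$, and we argue as in \cite{PugShu}. Fix $d$ and the $\xi_j$ with $j>d$. The functions $x^j/j!$, $1\le j\le d$, and the tail of $f_\xi$ generate a unitary representation of $\R^{d+1}$ on $L^2(\mu_\gamma)$. Let $m$ be the spectral measure of $F$. Then
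\[
\lim_{L\to\infty}\|F_L(\xi,\cdot)\|_2^2=m\bigl(\{y:\xi_1y_1+\ldots+\xi_dy_d+y_{d+1}=0\}\bigr).
\]
By Fubini's Theorem, the integral of this over $\xi_1,\ldots,\xi_d$ is at most $m(\{y_1=\ldots=y_d=0\})$. That number is the squared norm of the projection of $F$ onto the functions that are invariant under all $\varphi_p$ with $\deg p\le d$. It tends to zero as $d\to\infty$ because $\mu_\gamma$ is ergodic.
\end{proof}

In the next result, we assume nothing about the measure beyond Toda invariance. Note that diagonal matrices are fixed by all flows.
\begin{Theorem}\label{TCL}
Every Toda invariant measure on $\cJ_2$ has a unique representation
\[
\mu=\mu_{\rm diag}+\int_{\cL}\mu_\gamma\,d\pi(\gamma),
\]
with finite positive measures $\mu_{\rm diag}$ on the diagonal matrices and $\pi$ on $\cL$. The ergodic Toda invariant measures are the point masses at diagonal matrices and the $\mu_\gamma$, and $\gamma\mapsto\mu_\gamma$ is a homeomorphism onto its image.
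\end{Theorem}
To show that $A$ is automatically positive, we use a version of the virial theorem. It refers to the original Toda lattice $p(x)=x$, for which
\begin{equation}\label{Toda1}
\partial_ta_n^2=a_n^2(b_{n+1}-b_n),\qquad\dot b_n=a_n^2-a_{n-1}^2 .
\end{equation}
Let $\alpha(J)=\lim T^{-1}\int_0^Ta_0^2\,dt$, if this limit exists. By \eqref{Toda1}, we may replace $a_0$ with any $a_n$ here.
\begin{Lemma}\label{Lvir}
There is an absolute constant $c$ so that if $J\in\cJ_+$ and $\alpha(J)>0$, then
\[
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\ln\frac4{a_j^2}\le\frac c{\alpha(J)} .
\]
\end{Lemma}
\begin{proof}
Let $\ell_j=\ln(4/a_j^2)\ge0$ and $y_n=\ell_0+\ldots+\ell_{n-1}$, so $\dot y_n=b_0-b_n$. Summation by parts gives
\[
\frac d{dt}\sum_{j=1}^ny_jb_j=\sum_{j=1}^n(b_0-b_j)b_j-\sum_{j=0}^{n-1}\ell_ja_j^2+y_na_n^2=y_na_n^2+O(n).
\]
Take $T=y_n(0)/8$. On $[0,T]$, we then have $4T\le y_n\le12T$ and $|\sum y_jb_j|\le24nT$. Integration shows that $\int_0^Ta_n^2\,dt=O(n)$. By \eqref{Toda1}, also $\int_0^Ta_0^2\,dt=O(n)$, with an absolute constant. If $y_n(0)$ stays bounded, there is nothing to prove. Otherwise, $T\to\infty$, so the last integral is asymptotic to $\alpha(J)y_n(0)/8$.
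\end{proof}
\begin{proof}[Proof of Theorem \ref{TCL}]
By the ergodic theorem, $\alpha(J)$ exists almost surely, and $\int_{\{\alpha=0\}}a_n^2\,d\mu=0$ for all $n$. So almost every $J$ with $\alpha(J)=0$ is diagonal. A coefficient $a_n$ that vanishes once vanishes at all times, so $\alpha(J)>0$ implies that $J\in\cJ_+$. After splitting off $\mu_{\rm diag}$, we may thus assume that $\alpha>0$ almost surely and $\mu(\cJ_+)=1$.

We claim that $\mu$ is then shift invariant. Consider $\det[Q_{n_j}(p_i,q_j)]$, with integers $n_1,\ldots,n_m$. If we increase $n_1$ by one, then by Lemma \ref{Lcur}(a), the first column changes by $(\partial_{p_i}F)_i$, where $F$ is a diagonal entry of $q_1(J)$. By Lemma \ref{Lcur}(b), the other columns are gradients along the orbits. So the cofactors $H_i$ of the first column satisfy the Piola identity $\sum\partial_{p_i}H_i=0$. The determinant therefore changes by $\sum\partial_{p_i}(FH_i)$, which has integral zero. The same holds for the other columns. Hence $\det[Q_1(p_i,q_j)]$ and $\det[Q_0(p_i,q_j)]$ have the same integral, and Theorem \ref{Trig} shows that $S\mu=\mu$.

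By the ergodic theorem for the shift, the limits in the definition of $\cJ(\gamma)$ now exist almost surely and agree for the two signs. A priori, we might have $A=0$, but Lemma \ref{Lvir} excludes this. So almost every $J$ has a Lyapunov exponent $\gamma_J\in\cL$. Integrate Theorem \ref{TEQ}(a) with respect to $\mu$ to obtain $\mu=\int\mu_{\gamma_J}\,d\mu(J)$. This is the desired representation. It is unique because $\pi$ must be the law of $\gamma_J$, and the description of the ergodic measures follows.

Finally, $Q(x,x)=a_0^2$, so Theorem \ref{TLLN} shows that $\alpha(J)=\int a_0^2\,d\mu_\gamma>0$ on $\cJ(\gamma)$. If $\mu_{\gamma_n}\to\mu_\gamma$, then Lemma \ref{Lvir} gives $\inf A_n>0$. So the $\gamma_n$ stay in a compact subset of $\cL$. Since our map is continuous and injective, $\gamma_n\to\gamma$.
\end{proof}

\section{Spectral type}
For ergodic Jacobi matrices in general, a positive Lyapunov exponent is compatible with singular continuous spectrum. For the measures $\mu_\gamma$, it is not. The reason is that the currents also measure the spreading of wave packets.
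\begin{Theorem}\label{Tloc}
For all $\gamma\in\cL$ and $t\in\R$,
\begin{align*}
\sum_n|n|\int\bigl|(e^{itJ})_{n0}\bigr|^2\,d\mu_\gamma&=2\cE_\gamma(\cos tx)+2\cE_\gamma(\sin tx),\\
\sum_n|n|\int\bigl|(e^{itJ}\gamma(J))_{n0}\bigr|^2\,d\mu_\gamma&\le\int\gamma\,dk .
\end{align*}
For $\mu_\gamma$-almost every $J$, the spectral measures of $J$ are pure point on $\{x:\gamma(x)>0\}$.
\end{Theorem}
\begin{proof}
For $f\in\cB$, shift invariance and \eqref{Wick} give
\[
\sum_n|n|\int f(J)_{n0}^2\,d\mu_\gamma=2\int Q(f,f)\,d\mu_\gamma=2\cE_\gamma(f).
\]
This proves the first formula. By Lemma \ref{Lapp} and Fatou's Lemma, the left-hand side is still at most $2\cE_\gamma(f)$ if $f=\gamma\cos tx$ or $f=\gamma\sin tx$. So the second formula follows from \eqref{upper}.

Let $P_c$ be the projection onto the continuous subspace of $J$. By the RAGE Theorem, for every $L\ge1$,
\[
\|P_c\gamma(J)\delta_0\|^2\le\liminf_{T\to\infty}\frac1T\int_0^T\sum_{|n|>L}\bigl|(e^{itJ}\gamma(J))_{n0}\bigr|^2\,dt .
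\]
The right-hand side has expectation at most $L^{-1}\int\gamma\,dk$. Hence $P_c\gamma(J)\delta_0=0$ almost surely, and by shift invariance, $P_c\gamma(J)=0$ almost surely.
\end{proof}
We close with some questions that we have not answered. The measure $\mu_\gamma$ need not be ergodic for the shift alone, as the periodic tori show. We expect that it is mixing if $\gamma>0$ almost everywhere with respect to $dk$. We do not know whether the convergence in Theorem \ref{TEQ}(b) holds for almost every $\xi$. Finally, our proofs use the boundedness of $J$ throughout, so they do not cover the thermal measure of the Toda lattice or the KdV hierarchy.

\begin{thebibliography}{99}
\bibitem{Agg} A.\ Aggarwal, Effective velocities in the Toda lattice, arXiv:2503.11407.
\bibitem{AggNic} A.\ Aggarwal and M.\ Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
\bibitem{BBS} O.\ Babelon, D.\ Bernard, and F.A.\ Smirnov, Null-vectors in integrable field theory, \textit{Comm.\ Math.\ Phys.} 186 (1997), 601--648.
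\bibitem{CarKot} R.\ Carmona and S.\ Kotani, Inverse spectral theory for random Jacobi matrices, \textit{J.\ Stat.\ Phys.} 46 (1987), 1091--1114.
\bibitem{Dac} B.\ Dacorogna, \textit{Direct Methods in the Calculus of Variations,} 2nd ed., Springer, New York, 2008.
\bibitem{Doy} B.\ Doyon, Generalized hydrodynamics of the classical Toda system, \textit{J.\ Math.\ Phys.} 60 (2019), 073302.
\bibitem{DubYan} B.\ Dubrovin and D.\ Yang, Generating series for GUE correlators, \textit{Lett.\ Math.\ Phys.} 107 (2017), 1971--2012.
\bibitem{El03} G.A.\ El, The thermodynamic limit of the Whitham equations, \textit{Phys.\ Lett.\ A} 311 (2003), 374--383.
\bibitem{El16} G.A.\ El, Critical density of a soliton gas, \textit{Chaos} 26 (2016), 023105.
\bibitem{EKMV} G.A.\ El, A.L.\ Krylov, S.A.\ Molchanov, and S.\ Venakides, Soliton turbulence as a thermodynamic limit of stochastic soliton lattices, \textit{Phys.\ D} 152/153 (2001), 653--664.
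\bibitem{HR} I.\ Hur and C.\ Remling, Ergodic Jacobi matrices and conformal maps, \textit{Math.\ Phys.\ Anal.\ Geom.} 15 (2012), 121--162; arXiv:1108.5370.
\bibitem{JMS} M.\ Jimbo, T.\ Miwa, and F.\ Smirnov, Hidden Grassmann structure in the XXZ model III: introducing the Matsubara direction, \textit{J.\ Phys.\ A} 42 (2009), 304018.
\bibitem{JitLas} S.\ Jitomirskaya and Y.\ Last, Power-law subordinacy and singular spectra I, \textit{Acta Math.} 183 (1999), 171--189.
\bibitem{Knill} O.\ Knill, Isospectral deformations of random Jacobi operators, \textit{Comm.\ Math.\ Phys.} 151 (1993), 403--426.
\bibitem{Kot85} S.\ Kotani, On an inverse problem for random Schr\"odinger operators, \textit{Contemp.\ Math.} 41 (1985), 267--281.
\bibitem{KXZ} S.\ Kotani, J.\ Xu, and S.\ Zhang, Toda flow with unbounded initial data, arXiv:2604.05434.
\bibitem{NakSmi} A.\ Nakayashiki and F.A.\ Smirnov, Cohomologies of affine hyperelliptic Jacobi varieties and integrable systems, \textit{Comm.\ Math.\ Phys.} 217 (2001), 623--652.
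\bibitem{OngRem} D.C.\ Ong and C.\ Remling, Generalized Toda flows, \textit{Trans.\ Amer.\ Math.\ Soc.} 371 (2019), 5069--5081.
\bibitem{PugShu} C.\ Pugh and M.\ Shub, Ergodic elements of ergodic actions, \textit{Compositio Math.} 23 (1971), 115--122.
\bibitem{Rem} C.\ Remling, Toda maps, cocycles, and canonical systems, \textit{J.\ Spectr.\ Theory} 9 (2019), 1327--1365.
\bibitem{SodYud} M.\ Sodin and P.\ Yuditskii, Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions, \textit{J.\ Geom.\ Anal.} 7 (1997), 387--435.
\bibitem{Spo} H.\ Spohn, Generalized Gibbs ensembles of the classical Toda chain, \textit{J.\ Stat.\ Phys.} 180 (2020), 4--22.
\bibitem{SpoCR} H.\ Spohn, Collision rate ansatz for the classical Toda lattice, \textit{Phys.\ Rev.\ E} 101 (2020), 060103.
\bibitem{Tar} L.\ Tartar, Compensated compactness and applications to partial differential equations, in \textit{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV,} Pitman, Boston, 1979, 136--212.
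\bibitem{Teschl} G.\ Teschl, \textit{Jacobi Operators and Completely Integrable Nonlinear Lattices,} Mathematical Surveys and Monographs 72, American Mathematical Society, Providence, 2000.
\bibitem{VinYud} V.\ Vinnikov and P.\ Yuditskii, Functional models for almost periodic Jacobi matrices and the Toda hierarchy, \textit{Mat.\ Fiz.\ Anal.\ Geom.} 9 (2002), 206--219.
\bibitem{VolYud} A.\ Volberg and P.\ Yuditskii, Kotani-Last problem and Hardy spaces on surfaces of Widom type, \textit{Invent.\ Math.} 197 (2014), 683--740.
\end{thebibliography}
\end{document}
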